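\documentclass[12pt,a4paper]{article}
\usepackage{a4,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defini}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\curl}{curl}

\title{\sc The Maxwell Compactness Property and the $L^p$-Cohomology of Subanalytic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every bounded subanalytic submanifold of $\R^N$ has the Maxwell compactness property, whatever its dimension and the singularities of its closure. Its Hodge Laplacian obeys Weyl's law, and its $L^p$-cohomology is finite dimensional for all $1<p<\infty$. The underlying estimates are uniform in subanalytic families. In particular, every singular projective variety has finite dimensional $L^2$-cohomology and discrete spectrum on forms of all degrees.

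\medskip
\noindent{\bf AMS MSC-Classifications} 35Q61, 58A14, 32B20, 35P20, 03C64
\end{abstract}

\tableofcontents

\section{Introduction}

The solution theory of the generalized Maxwell equations on a Riemannian manifold $M$ rests on one compact embedding. A sequence of $q$-forms $E$ with vanishing tangential trace, for which $E$, $dE$ and $\delta E$ are bounded in $L^2$, should have a subsequence converging in $L^2$. This is the \emph{Maxwell compactness property} (MCP). For smooth boundaries it follows from regularity theorems such as those of Kuhn and Pauly \cite{KP}. Near a singular boundary the fields leave $H^1$, and the MCP becomes a hypothesis. The closed ranges, Poincar\'e estimates and static solution theory in \cite[Appendix A.3]{KP} are derived from it and its local version.

We show that this hypothesis holds for every bounded geometry described by finitely many analytic equations and inequalities:

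\medskip
{\sf Let $M\subset\R^N$ be a bounded smooth submanifold, for example an open set, which is subanalytic. Then $M$ has the MCP, and the eigenvalues of its Hodge Laplacian satisfy Weyl's law. For every $1<p<\infty$ the exterior derivative has closed range in $L^p$, and the $L^p$-cohomology is finite dimensional.}
\medskip

Nothing is assumed about the closure of $M$. It may have slits, tangencies, and cusps nested to any depth along singular sets of any dimension. The precise statements are in Section \ref{results}. For bounded measurable, uniformly positive media $\varepsilon,\mu$ they give the Fredholm alternative for the static and time-harmonic systems
$$dE=G,\quad\delta\varepsilon E=f\qquad\text{and}\qquad dE+i\omega\mu H=G,\quad\delta H+i\omega\varepsilon E=F.$$
They also apply to the regular part of any algebraic variety in projective space.

The proof never constructs a normal form for the metric. It works with weighted de Rham complexes whose coefficients lie in a finite dimensional complex. By folding $\R^N$ along Lipschitz graphs we pass to such a complex on the region $0<f_1<\dots<f_N$, with weights that vary slowly in $\log f$. There the shortest variable $f_1$ can be integrated out, and the result is a complex of the same kind in one variable less. Logarithms appear in this step, so the induction takes place in the o-minimal structure $\R_{\rm an,exp}$.

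Weck \cite{Weck} gave the first proof of the MCP for nonsmooth boundaries. Weber \cite{Weber} and Picard \cite{Picard} treated cone conditions and Lipschitz boundaries; see \cite{BPS} for mixed boundary conditions and \cite{LSW} for a recent account. Witsch \cite{Witsch} and Picard, Weck and Witsch \cite{PWW} admitted certain cusps in $\R^3$.

For singular spaces the subject begins with Cheeger's cones and horns \cite{Cheeger}; see \cite{Youssin} for $p\ne2$. Finite dimensionality of the $L^2$-cohomology of projective varieties is predicted by the conjecture of Cheeger, Goresky and MacPherson \cite{CGM}. For normal surfaces and isolated singularities see \cite{HP,Ohsawa}. Li and Tian \cite{LT} proved discreteness of the spectrum on functions. For subanalytic manifolds, Valette \cite{V21} computed the $L^p$-cohomology when $p$ is large or close to $1$. To our knowledge, finiteness for all $p$ and compactness in all dimensions and degrees are new. We do not identify the cohomology with intersection cohomology, and our constants are not effective.

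\section{Preliminaries and definitions}

We fix $1<p<\infty$ and consider real forms. \emph{Subanalytic} means globally subanalytic, that is, definable in $\R_{\rm an}$. For bounded sets this is the usual notion. \emph{Definable} means definable in $\R_{\rm an,exp}$. Both structures are o-minimal \cite{DMM}, and we use cell decomposition, triangulation and Hardt's triviality theorem \cite{vdD} freely.

All sets and functions may depend on a parameter $a$, which is often suppressed. They are called subanalytic or definable if they are so jointly with $a$. Auxiliary parameters are adjoined to $a$. {\it Unless stated otherwise, Lipschitz constants and the constants in $\lesssim$ and $\asymp$ are independent of $a$.} A positive function on a subset of $(0,\infty)^n$ is \emph{moderate} if
$$|\log w(f)-\log w(\tilde f)|\lesssim1+|\log f-\log\tilde f|,$$
where logarithms are taken componentwise. $B_R$ is the open ball of radius $R$ about the origin.

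The derivative $d$ is taken in the sense of distributions, without boundary conditions. $H^q_p(M)$ is the space of closed $q$-forms in $L^p(M)$ modulo those with a primitive in $L^p(M)$. For $p=2$ we regard $d$ as a closed operator with maximal domain and put $\Delta_q=dd^*+d^*d$ on $q$-forms. Let $\mathcal N_q(M,\lambda)$ be the dimension of its spectral subspace for $[0,\lambda)$. We say that $M$ has the MCP if
$$\dom d\cap\dom d^*\hookrightarrow L^2(M)$$
is compact in all degrees. For oriented $M$ the star operator turns this into the formulation with vanishing tangential trace used in \cite{KP}.

\begin{defini}
A \emph{weighted complex} on an open set $G\subset\R^n$ consists of
\begin{itemize}
\item a finite dimensional cochain complex $(C,\partial)$ and finitely many homogeneous functionals $\lambda_i$ spanning its dual, all independent of $a$;
\item weights $w_i>0$ on $G$ which, for each $a$, are locally bounded above and below.
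\end{itemize}
We put $|c|_x=\sum_iw_i(x)|\lambda_i(c)|$. For a $C$-valued form $E=\sum_Idx^I\otimes E_I$ we set
$$\norm E_G^p=\sum_I\int_G|E_I(x)|_x^p\,dx,\qquad DE=dE+\sum_I(-1)^{|I|}dx^I\otimes\partial E_I.$$
The words `closed' and `primitive' refer to $D$.
\end{defini}

\begin{defini}
Let $G'\subset G$ be open. A weighted complex has \emph{property} $\mathsf P(G,G')$ if there are $k_0$ and $c$, independent of $a$, as follows. Every space of closed forms of finite norm on $G$ whose dimension exceeds $k_0$ contains some $E\ne0$ with
$$E=DA\ \text{ on }G',\qquad\norm A_{G'}\le c\norm E_G.$$
\end{defini}

Two simple principles will be used repeatedly.

\emph{Transfer.} Let $\Pi$ be a uniformly bounded linear map from the closed forms of one complex to those of another. Suppose that each primitive $B$ of $\Pi E$ yields a primitive of $E$ of norm $\lesssim\norm B+\norm E$, on the respective smaller sets. Then property $\mathsf P$ passes from the second complex to the first. (If $\Pi$ is not injective on the given space, take $E$ in its kernel and $B=0$.)

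\emph{Exhaustion.} If $\mathsf P(G,G'_j)$ holds with the same constants for an increasing sequence $G'_j$, then it holds for the union. Indeed, the given space may be assumed finite dimensional. Along a subsequence the normalized forms $E_j$ converge, and their primitives converge weakly.

We also need integration along one coordinate $y$. Denote the other coordinates by $z$. For a Lipschitz function $\psi$ of $z$, and possibly of one further variable, let $\psi^*$ be the pullback obtained by substituting $y=\psi$. Let $I_\psi^\chi E=\int_\psi^\chi\iota_{\partial_y}E\,dy$. Cartan's formula gives
\begin{equation}\label{cartan}
DI_\psi^\chi+I_\psi^\chi D=\chi^*-\psi^*.
\end{equation}
Let $C^{[K]}$ be the tensor product of $C$ with the cochain complex of a path with $K$ edges. With the usual sign rule, forms with values in $C^{[K]}$ are tuples $(v,e)=(v_0,\dots,v_K;e_1,\dots,e_K)$ of $C$-valued forms, and
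$$D(v,e)=(Dv_k\,;\ v_k-v_{k-1}-De_k).$$
By \eqref{cartan}, any functions $\psi_0,\dots,\psi_K$ define a chain map
\begin{equation}\label{Pi}
\Pi E=\big(\psi_k^*E\,;\ I_{\psi_{k-1}}^{\psi_k}E\big).
\end{equation}

\section{Compactness theorems}\label{results}

Let $M=M_a\subset\R^N$ be a subanalytic family of bounded smooth submanifolds of dimension $m\ge1$, with the induced metrics. They need not be closed or connected. A single bounded subanalytic manifold is a special case.

\begin{theo}\label{main}
Let $1<p<\infty$. There are $k_0$ and $c$, independent of $a$, such that every space of closed $q$-forms in $L^p(M_a)$ whose dimension exceeds $k_0$ contains some $E\ne0$ with
$$E=dA,\qquad\norm A_{L^p(M_a)}\le c\,\diam(M_a)\,\norm E_{L^p(M_a)}.$$
In particular $\dim H^q_p(M_a)\le k_0$, and $d$ has closed range in $L^p(M_a)$.
\end{theo}

\begin{theo}\label{mcp}
Every $M_a$ has the MCP. Moreover, for $0\le q\le m$:
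\begin{itemize}
\item[\bf(i)] With a constant $c$ independent of $a$ and of $\lambda>0$,
$$\mathcal N_q(M_a,\lambda)\le c\big(1+\lambda\diam(M_a)^2\big)^{m/2}.$$
\item[\bf(ii)] If $\omega_m$ denotes the volume of the unit ball of $\R^m$, then
$$\lim_{\lambda\to\infty}\lambda^{-m/2}\mathcal N_q(M_a,\lambda)=\binom mq\frac{\omega_m\vol(M_a)}{(2\pi)^m}.$$
\end{itemize}
\end{theo}

Complex projective space embeds isometrically, as a real algebraic manifold, into a space of Hermitian matrices. This gives:

\begin{cor}
Let $M$ be the regular part of an irreducible complex projective variety, with the Fubini--Study metric. Then its $L^2$-cohomology is finite dimensional and is represented by harmonic forms. In every degree, $\Delta_q$ has discrete spectrum and satisfies Weyl's law.
\end{cor}

\begin{rem}\label{media}
The MCP is unaffected by bounded, symmetric, uniformly positive transformations of the forms \cite[Appendix A.3]{KP}. Hence it holds for all such media and for all measurable metrics equivalent to the induced one. Intersecting with balls shows that exterior domains with compact subanalytic complement have the local compactness property required there.
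\end{rem}

\section{Proofs}

\subsection{Reduction to the whole space}

\begin{lem}\label{whole}
Let $X_a\subset\R^N$ be a subanalytic family of nonempty compact sets. The complex with $C=\R$, weight $w=t/(t+\dist(\cdot,X_a))$ and parameters $a$ and $t\in(0,1)$ has property $\mathsf P(\R^N,B_R)$ for every $R$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{main}, assuming Lemma \ref{whole}]
After a similarity we have $\diam M=1$ and $M\subset B_2$. Let $M^s$ be the set of points of $M$ at distance more than $s$ from $\overline M\setminus M$. It is relatively compact in $M$. Let $r>0$ be small, depending on $a$ and $s$. The normal discs of radius $r$ over $M^s$ then form an open set $U\subset B_3$. The nearest point projection $\pi$ to $M$ is smooth near $X=\overline U$, and
$$\norm{\pi^*E}_{L^p(X)}\lesssim r^{(N-m)/p}\norm E_{L^p(M)}.$$
The sets $X$ belong to a subanalytic family with parameters $(a,s,r)$. Their Betti numbers are therefore bounded by some $b$. Let $k_1$ be the dimension bound which Lemma \ref{whole} gives for this family and $R=3$.

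Take a finite dimensional space of closed $q$-forms in $L^p(M)$ of dimension greater than $k_1+b$. The set $X$ has arbitrarily small neighbourhoods homotopy equivalent to it, and forms in $L^p_{\rm loc}$ compute de Rham cohomology. Hence, for $E$ in a subspace $V$ of dimension greater than $k_1$, the form $\pi^*E$ has an $L^p$ primitive near $X$ which depends linearly on $E$. Cutting off this primitive, we obtain a closed, compactly supported $\tilde E\in L^p(\R^N)$, linear in $E$ and equal to $\pi^*E$ on $X$.

As $t\to0$, the weight $w$ decreases to the indicator function of $X$. Since $\dim V<\infty$, there is $t>0$ with
$$\norm{w\tilde E}_{L^p(\R^N)}\lesssim r^{(N-m)/p}\norm E_{L^p(M)}\qquad\text{for all }E\in V.$$
By Lemma \ref{whole}, for some $0\ne E\in V$ the form $\pi^*E$ has a primitive $A$ on $U$ whose $L^p$-norm obeys the same bound.

If $m=N$, then $U=M^s$. Otherwise take a Thom form of the normal bundle, twisted by its orientation bundle, which is a fixed radial bump on each fibre. Scale it to radius $r$. For small $r$ its pointwise norm is $\lesssim r^{m-N}$. Multiplying $A$ by it and integrating over the fibres gives a primitive of $\pm E$ on $M^s$, of norm
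$$\lesssim r^{(m-N)/p}\norm A_{L^p(U)}\lesssim\norm E_{L^p(M)}.$$
Now let $s\to0$ and argue by exhaustion. The last assertion of the theorem holds because a closed operator whose range has finite codimension has closed range.
\end{proof}

\subsection{Folding}

We replace the coordinates of $\R^N$, one at a time, by variables in which the weights are moderate. The combination of regular projections and preparation used for this goes back to Valette's Lipschitz triangulations \cite{V05}.

A weighted complex on $\R^j\times(0,\infty)^{N-j}$ is of \emph{type} $j$ if its weights $w(x,f)$ are subanalytic and satisfy the following conditions.
\begin{itemize}
\item[(W1)] $\log w$ is Lipschitz in $x$, uniformly in $f$, with a constant that may depend on $a$.
\item[(W2)] There are a finite subanalytic partition of $\R^j$ and finitely many subanalytic functions $h_\nu>0$ on $\R^j$ such that, for $x,\tilde x$ in the same part,
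$$\Big|\log\frac{w(x,f)}{w(\tilde x,\tilde f)}\Big|\lesssim1+|\log f-\log\tilde f|+\sum_\nu\Big|\log\frac{h_\nu(x)}{h_\nu(\tilde x)}\Big|.$$
\end{itemize}
The complex of Lemma \ref{whole} is of type $N$, with $h_1=w$. So that lemma is contained in the next one.

\begin{lem}\label{fold}
A complex of type $j$ has property
$$\mathsf P\big(\R^j\times(0,\infty)^{N-j},\ B_R\times(0,R)^{N-j}\big)\qquad\text{for every }R.$$
\end{lem}

We shall reduce this to a model problem. For $b>1$ let
$$O_n(b)=\{f\in(0,\infty)^n: f_i<bf_{i+1}\text{ for }1\le i\le n\},\qquad f_{n+1}:=1.$$

\begin{lem}\label{model}
A weighted complex on $O_n(b)$ with definable moderate weights has property $\mathsf P(O_n(b),O_n(b'))$ for $1<b'<b$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{fold}, assuming Lemma \ref{model}]
We first record a homotopy inverse of \eqref{Pi}. Let the $\psi_k$ depend on $z$ and on a new variable $s$. Let $F^*$ denote the substitution $s=F(z,y)$. For functions $\varphi_1,\dots,\varphi_K$ of $(z,y)$, with $\varphi_0=1$ and $\varphi_{K+1}=0$, put
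\begin{align*}
\mathcal R(v,e)&=\sum_{k=0}^K(\varphi_k-\varphi_{k+1})F^*v_k+\sum_{k=1}^Kd\varphi_k\wedge F^*e_k,\\
\mathcal HE&=\sum_{k=0}^K(\varphi_k-\varphi_{k+1})I_{\psi_k(z,F)}^yE.
\end{align*}
The product rule and \eqref{cartan} give
\begin{equation}\label{retract}
D\mathcal R=\mathcal RD,\qquad E=\mathcal R\Pi E+D\mathcal HE\quad\text{if }DE=0.
\end{equation}
Thus a primitive $B$ of $\Pi E$ yields the primitive $\mathcal RB+\mathcal HE$ of $E$. Below, all maps are Lipschitz and all operators are bounded in $L^p_{\rm loc}$, so these identities extend from smooth forms by mollification.

We argue by induction on $j$. Each weight $w$ of $C$ gives one weight for each component $v_k$ and $e_k$ of $C^{[K]}$, attached to the same functional. The letter $\Lambda$ denotes a sufficiently large integer.

\medskip
\emph{The case $j=0$.} Here the weights are moderate on $(0,\infty)^N$. Pick two coordinates $f_i,f_l$. Put $y=f_i-f_l$, and include $\varrho=f_i+f_l$ among the coordinates $z$, so that $|y|<\varrho$. Take $K=1$, $\psi_0=s$, $\psi_1=-s$ and $F=-|y|$. Let $\varphi_1$ increase affinely from $0$ to $1$ on $|y|\le\varrho/2$ and be constant on either side. Give $v_0,v_1,e_1$ the weights
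$$w(z,s),\qquad w(z,-s),\qquad w(z,0)\varrho^{-1}(1-|s|/\varrho)^\Lambda.$$
They are moderate in the coordinates $(\varrho\pm s)/2$.

On $|y|\le|s|$ we have $w(z,y)\gtrsim w(z,0)(1-|s|/\varrho)^\Lambda$. So $\Pi$ is bounded, by H\"older's inequality. The map $\mathcal R$ is bounded because $|d\varphi_1|\lesssim1/\varrho$ and $w\asymp w(z,0)$ on $|y|\le\varrho/2$. The operator $\mathcal H$ integrates only within this zone and vanishes outside it, so it is bounded on bounded sets.

The substitution $F$ replaces $(f_i,f_l)$ by their minimum and maximum. A primitive of $\Pi E$ on a bounded open set therefore gives a controlled primitive of $E$ on its preimage. A fixed finite sequence of such substitutions sorts the coordinates, and maps $(0,R)^N$ into $O_N(R+1)$. Lemma \ref{model} and transfer finish this case.

\medskip
Now let $j\ge1$. Write $x=(x',y)$ and $z=(x',f)$.

\emph{Step 1: walls.} Apply the preparation theorem (Lemma \ref{facts}(i)) to the $h_\nu$ in each coordinate direction. Let $Z\subset\R^j$ be the union of the boundaries of all resulting cells, the boundaries of the parts in (W2), and the closures of the graphs of the centres $\theta$. It is closed and has empty interior. Along a coordinate segment that is shorter than its distance from $Z$, each $h_\nu$ changes by a bounded factor. Chaining such segments gives
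\begin{equation}\label{harnack}
h_\nu(x)\asymp h_\nu(\tilde x)\qquad\text{if }|x-\tilde x|\le\tfrac12\dist(x,Z).
\end{equation}
This estimate, the type of the complex, and the assertion for all $R$ are invariant under uniformly bi-Lipschitz subanalytic maps of $\R^j$ fixing $0$. By Lemma \ref{facts}(ii) we may thus assume that $Z$ lies in finitely many Lipschitz graphs over $\R^{j-1}$. Truncate these functions at $\pm(R+2)$, add these two constants, and sort. We get Lipschitz functions
$$-R-2=\xi_0^0\le\xi_1^0\le\dots\le\xi_J^0=R+2$$
of $x'$ such that the open bands between their graphs avoid $Z$.

By (W1) we can choose a subanalytic $t=t(a)\in(0,1]$ such that all $\log w$ are $1/t$-Lipschitz in $x$. Shifts of size $O(t)$ then change the weights by bounded factors. Put
$$\xi_i=\xi_i^0+10it,\qquad g_i^0=\xi_i^0-\xi_{i-1}^0,\qquad g_i=g_i^0+10t,\qquad F=\min_i|y-\xi_i|.$$
For $\xi_0\le y\le\xi_J$ we have
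\begin{equation}\label{vertical}
w(z,y)\asymp w(z,\tilde y)\qquad\text{if }|y-\tilde y|\le\tfrac12\big(F(z,y)+t\big).
\end{equation}
For $F\le100Jt$ this follows from the choice of $t$. For larger $F$ it follows from \eqref{harnack} and (W2), because the distance from a Lipschitz graph is comparable to the vertical distance.

\emph{Step 2: the fold.} For $\sigma\in[1,2]$, $s>0$ and $1\le i\le J$ put
$$\mu_i=\min\{\max\{s,\sigma t\},\sigma g_i/5\},\qquad\psi_{2i-2}=\xi_{i-1}+\mu_i,\qquad\psi_{2i-1}=\xi_i-\mu_i,$$
and let $K=2J-1$. Each $\varphi_k$ increases affinely in $y$ from $0$ to $1$ on one interval and is constant on either side. For $\varphi_{2i-1}$ this interval is the middle fifth of $[\xi_{i-1},\xi_i]$. For $\varphi_{2i}$, $1\le i<J$, it is $[\xi_i-t,\xi_i+t]$. We replace $\Pi$ and $\mathcal H$ by their averages over $\sigma$. Since $\mathcal R$ does not depend on $\sigma$, \eqref{retract} remains true. The new weights are
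\begin{align*}
&w(z,\psi_k|_{\sigma=1})\min\{1,g_i/s\}&&\text{for }v_k,\ k\in\{2i-2,2i-1\},\\
&w(z,\xi_{i-1}+g_i/5)\,g_i^{-1}\min\{s/g_i,g_i/s\}^\Lambda&&\text{for }e_{2i-1},\\
&w(z,\xi_i)\,t^{-1}\min\{1,t/s\}^\Lambda&&\text{for }e_{2i}.
\end{align*}
The functions $\psi_k$ and $F$ are uniformly Lipschitz. It therefore suffices to check the bounds for fixed $z$.

Consider $\Pi$. Where $\sigma t<s<\sigma g_i/5$, the bound for $v_k$ is a change of variables. The two remaining ranges of $s$ contribute values of $|wE|^p$ at distance $\sigma t$ and $\sigma g_i/5$ from a wall, multiplied by $O(t)$ and $O(g_i)$ respectively. Their averages over $\sigma$ are $\lesssim\int|wE|^pdy$.

The integral defining $e_{2i}$ extends over a length $\lesssim\max\{s,t\}$. On that interval, \eqref{vertical} gives $w\gtrsim w(z,\xi_i)\min\{1,t/s\}^{\Lambda-2}$. The integral defining $e_{2i-1}$ extends over a length at most $g_i$, and there $w\gtrsim w(z,\xi_{i-1}+g_i/5)\min\{1,s/g_i\}^\Lambda$. In both cases H\"older's inequality and integration in $s$ give the required bound. So $\Pi$ is bounded.

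Consider $\mathcal R$ and $\mathcal H$ on $|y|<R$. Where $\varphi_k\ne\varphi_{k+1}$, the weight of $v_k$ at $s=F$ is $\asymp w(z,y)$. Where $d\varphi_k\ne0$, the weight of $e_k$ at $s=F$ is $\gtrsim w(z,y)|d\varphi_k|$. Since $|\partial_yF|=1$ on boundedly many intervals, $\mathcal R$ is bounded. The integrals in $\mathcal H$ stay inside one of the zones $|y-\xi_i|\le2t$ or $\xi_{i-1}+g_i/5\le y\le\xi_i-g_i/5$. These have bounded length, and $w$ is constant on them up to a bounded factor. So $\mathcal H$ is bounded.

A primitive of $\Pi E$ is given only for $s>0$, whereas $F=0$ on the walls. Near $y=\xi_i$ only the components $v_{2i-1},v_{2i},e_{2i}$ enter $\mathcal R$, and their weights do not depend on $s$ for $s<t$. These components and their exterior derivatives are thus in $L^p$ up to $s=0$, locally in $z$. Even reflection preserves the domain of $d$ and commutes with $d$. Hence $D\mathcal R=\mathcal RD$ also holds across the walls.

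\emph{Step 3: the new complex is of type $j-1$.} Condition (W1) is clear. The explicit factors in the new weights satisfy (W2) once the $g_i$ are included among the new functions $h$. Up to shifts of size $O(t)$, the remaining factor is $w$ evaluated at a point $x=(x',\zeta(x',s))$, where $\zeta$ is one of
$$\xi_i^0,\qquad\xi_{i-1}^0+g_i^0/5,\qquad\xi_{i-1}^0+\min\{s,g_i^0/5\},\qquad\xi_i^0-\min\{s,g_i^0/5\}.$$
The part in (W2) which contains this point does not depend on $s$. We partition $\R^{j-1}$ so that it is constant. It remains to verify the inequality in (W2) for the functions $H(x',s)=h_\nu(x',\zeta(x',s))$. They are moderate in $s$ by \eqref{harnack}.

Preparation gives $H\asymp\alpha(x')|s-\theta(x')|^r$ on cells. This is comparable to a monomial in $s$ for $s<|\theta|/2$ and for $s>2|\theta|$. In between, $H\asymp H(x',|\theta|)$. So on each part of a finer partition of $\R^{j-1}$ there are subanalytic functions $0=c_0<c_1<\dots<c_l=\infty$ and $\alpha_k>0$ with
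$$H(x',s)\asymp\alpha_k(x')s^{r_k}\qquad\text{for }c_{k-1}(x')\le s\le c_k(x').$$
Let $x',\tilde x'$ lie in one part, and let $s$ lie in the $k$-th interval over $x'$. The $k$-th interval over $\tilde x'$ contains a point $\tilde s$ with
$$|\log(s/\tilde s)|\le\sum_{0<i<l}\big|\log\big(c_i(x')/c_i(\tilde x')\big)\big|.$$
Comparing $H(x',s)$ with $H(\tilde x',\tilde s)$ and using moderateness in $s$, we obtain (W2) with the $\alpha_k$ and $c_i$ as new functions $h$.

The induction hypothesis for a larger $R$ and transfer complete the proof.
\end{proof}

\subsection{The model problem}

\begin{proof}[Proof of Lemma \ref{model}]
We use induction on $n$. For $n=0$ take $k_0=\dim C$. Let $n\ge1$ and write
$$y=f_1,\qquad x=(f_2,\dots,f_n),\qquad\ell=f_2.$$
For $n=1$ the space of the $x$ is a point and $\ell=1$. On $O_n(b)$ we have
\begin{equation}\label{order}
y\lesssim\ell\lesssim f_i\lesssim1\qquad(i\ge2).
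\end{equation}
We split $D=d_x+D_y$, where $D_y$ comprises the derivative in $y$ and $\partial$. Fix $b'<b_1<b_2<b$.

\emph{Step 1: smoothing.} Average the pullbacks of a closed form $E$ under the maps $f_i\mapsto e^{\sigma_i}f_i$ against a smooth probability density supported near $\sigma=0$. On $O_n(b_2)$ the homotopy formula shows that this changes $E$ by $DA$ with $\norm A\lesssim\norm E$. On each component the average is a convolution in $\log f$, and the weights are moderate. So we may assume that $E$ is smooth on $O_n(b_2)$ and that
\begin{equation}\label{smooth}
\norm E+\sum_i\norm{f_i\partial_iE}\lesssim\mathcal E,
\end{equation}
where $\mathcal E$ is the norm of the original form.

\emph{Step 2: cutting the fibres.} We introduce a new parameter $T>0$. By exhaustion it suffices to find primitives on $O_n(b')\cap\{y>e^{-T}\}$. Write $\norm\cdot_x$ for the weighted $L^p$-norm in $y$ at fixed $x$. Lemma \ref{cuts} provides definable functions
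$$y_0(x)<\dots<y_K(x),\qquad y_0\le e^{-T},\quad y_K=b_1\ell,\quad\log(y_k/y_{k-1})\ge1,$$
with $\log y_k$ Lipschitz in $\log x$, such that
\begin{equation}\label{poincare}
\norm u_x\lesssim\ell\norm{u'}_x\qquad\text{if }u\in W^{1,p}((y_0,y_K),C)\text{ vanishes at all }y_k.
\end{equation}
Define $\Pi$ by \eqref{Pi} with $\psi_k=y_k$. It produces $C^{[K]}$-valued forms on $O_{n-1}(b_1)$.

Fix $x_*$, and let $|\log x-\log x_*|<1$. Let $Y(\cdot,x)$ be the homeomorphism which sends $y_k(x_*)$ to $y_k(x)$ and is affine between these points in logarithmic coordinates. By \eqref{order},
\begin{equation}\label{chart}
Y\asymp y,\qquad\partial_yY\asymp1,\qquad|\nabla_xY|\lesssim y/\ell,\qquad|\nabla_x\partial_yY|\lesssim1/\ell.
\end{equation}
Hence $\Theta(y,x)=(Y(y,x),x)$ is uniformly bi-Lipschitz, and the weights at $\Theta(y,x)$ are comparable to those at $(y,x_*)$. We call $\Theta$ the chart at $x_*$.

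\emph{Step 3: the complex on the base.} Let $\mathcal V_x$ be the complex of $C$-valued forms $u=v+dy\wedge h$ on $(y_0(x),y_K(x))$ with $v\in W^{1,p}$ and $h\in L^p$. Its differential is
$$D_yu=\partial v+dy\wedge(v'-\partial h).$$
The chain map $\Pi_xu=\big(v(y_k);\int_{y_{k-1}}^{y_k}h\big)$ sends $\mathcal V_x$ onto $C^{[K]}$. We give $C^{[K]}$ the quotient of the graph norm at scale $\ell$:
\begin{equation}\label{quot}
\mathsf n_x(c)=\inf\{\norm u_x+\ell\norm{D_yu}_x:\ \Pi_xu=c\}.
\end{equation}
Then $\ell\,\mathsf n_x(\partial c)\le\mathsf n_x(c)$. Pullback by $Y(\cdot,x)$ shows that $\mathsf n_x\asymp\mathsf n_{x_*}$ in the chart at $x_*$. Since $O_{n-1}(b_1)$ is convex in logarithmic coordinates, $\mathsf n_x(c)$ is moderate in $x$, uniformly in $c\ne0$. By Lemmas \ref{quotient} and \ref{tame}(ii),
$$\mathsf n_x(c)\asymp\sum_iW_i(x)|\lambda_i'(c)|$$
with fixed homogeneous functionals $\lambda_i'$ and definable moderate weights $W_i$. By induction this weighted complex has property $\mathsf P(O_{n-1}(b_1),O_{n-1}(b'))$. It remains to verify the two hypotheses of the transfer principle.

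\emph{Step 4: $\Pi$ is bounded.} Cover the base by charts $\Theta_\nu$, centred at points $x_\nu$, with bounded overlap. Let $\theta_\nu(x)$ be a subordinate smooth partition of unity with $|d\theta_\nu|\lesssim1/\ell$.

In a chart, $\Theta^*E$ is a sum of terms $(E_I\circ\Theta)\,dx^I$ and $(E'_I\circ\Theta)\,dY\wedge dx^I$. Moreover $d_x(dY)=d_x(\partial_yY)\wedge dy$. By \eqref{order} and \eqref{chart}, the form $\ell\,d_x\Theta^*E$ is therefore bounded pointwise by the values of $E$ and $f_i\partial_iE$. Since $E$ is closed,
$$D_y\Theta^*E=-d_x\Theta^*E.$$
So the coefficients of the $dx^I$ in $\Theta_\nu^*E$ take values in $\mathcal V_{x_\nu}$, with controlled graph norm. The form $\Pi E$ is obtained by applying $\Pi_{x_\nu}$ to them. Summing over $\nu$ and using \eqref{smooth}, we get $\norm{\Pi E}\lesssim\mathcal E$.

\emph{Step 5: lifting a primitive.} Let $DB=\Pi E$ on $O_{n-1}(b')$. Since $\ell\partial$ is bounded for $\mathsf n_x$, we have $\norm{\ell\,dB}\lesssim\norm B+\mathcal E$. Choose linear, degree preserving right inverses $S_\nu$ of $\Pi_{x_\nu}$ which are uniformly bounded from $\mathsf n_{x_\nu}$ to the graph norm. They exist because $\dim C^{[K]}$ is fixed. Let them act on the coefficients of $B$, and put
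$$A=\sum_\nu\theta_\nu\,(\Theta_\nu^{-1})^*S_\nu B.$$
From $DS_\nu B=S_\nu dB+D_yS_\nu B$ we obtain
$$\norm A+\norm{\ell\,DA}\lesssim\norm B+\mathcal E.$$
In its own chart, each summand of $A$ is a finite sum of products of a form in $x$ with a fixed element of $\mathcal V_{x_\nu}$. The same holds for its derivative. On such products $\Pi$ is defined and \eqref{cartan} holds. Also, $\Pi$ commutes with multiplication by functions of $x$. Hence $\Pi A=B$, and the closed form $E'=E-DA$ satisfies $\Pi E'=0$.

Put $A'=I_{y_0}^yE'$. Since $y_0^*E'=0$, \eqref{cartan} gives $DA'=E'$. Since all integrals $I_{y_{k-1}}^{y_k}E'$ vanish, $A'$ vanishes at every $y_k$. By \eqref{poincare},
$$\norm{A'}\lesssim\norm{\ell E'}\lesssim\norm B+\mathcal E.$$
Thus $A+A'$ is the required primitive of $E$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\subsection{Compactness and eigenvalues}

\begin{proof}[Proof of Theorem \ref{mcp}]
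Let $p=2$, and let $Z^q$ be the space of closed $q$-forms. The operator $\Delta_q$ is the direct sum of $dd^*$ on $Z^q$ and of an operator unitarily equivalent to a part of $dd^*$ on $Z^{q+1}$. A nonzero $E\in Z^q$ in the spectral subspace of $dd^*$ for $[0,\mu^{-2})$ has no primitive $A$ with $\norm A\le\mu\norm E$. Otherwise
\begin{equation}\label{spec}
\norm E^2=\langle A,d^*E\rangle<\norm E^2.
\end{equation}
On the orthogonal complement of this subspace in $Z^q$, the operator $d^*(dd^*)^{-1}$ is a linear choice of primitives of norm at most $\mu$.

We now glue local primitives by the \v Cech--de Rham method, in the spirit of McGowan \cite{McG}. Cover $\R^N$ by the open cubes $Q_i$ of side $2\epsilon$ centred on the lattice $\epsilon\mathbb Z^N$. Take a subordinate partition of unity $\theta_i$ with $|d\theta_i|\lesssim1/\epsilon$. Let $n(M,\epsilon)$ be the number of cubes that meet $M$.

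The intersections of $M_a$ with open boxes form a subanalytic family. Apply Theorem \ref{main} and \eqref{spec} to it. On each set $M\cap Q_{i_0}\cap\dots\cap Q_{i_l}$ we obtain a linear choice of primitives of norm $\lesssim\epsilon$, defined on a subspace of bounded codimension of the closed forms. In degree zero this subspace is $\{0\}$.

Let $\check\partial$ be the \v Cech coboundary, and let $q\ge1$. After imposing $O(n(M,\epsilon))$ linear conditions on $E\in Z^q$, we find successively \v Cech $l$-cochains $A^l$ of $(q-1-l)$-forms with
$$dA^0=E,\qquad dA^l=\check\partial A^{l-1},\qquad\check\partial A^{q-1}=0,\qquad\norm{A^l}\lesssim\epsilon^{l+1}\norm E.$$
The norms are square sums over the intersections. Put $(\kappa G)_{i_1\dots i_l}=\sum_i\theta_iG_{ii_1\dots i_l}$, so that $\check\partial\kappa G=G$ for cocycles $G$. Define
$$G^{q-1}=A^{q-1},\qquad G^{l-1}=A^{l-1}-d\kappa G^l.$$
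By downward induction, $\check\partial G^l=0$, $dG^l=dA^l$ and $\norm{G^l}\lesssim\epsilon^{l+1}\norm E$. So $G^0$ is a primitive of $E$ on $M$ of norm $\lesssim\epsilon\norm E$. For $q=0$ the same number of conditions forces $E=0$. With \eqref{spec} we conclude that, for some $c>0$,
\begin{equation}\label{count}
\mathcal N_q(M,c\epsilon^{-2})\lesssim n(M,\epsilon).
\end{equation}
For $\epsilon\le\diam M$ the entropy bound by Vitushkin variations \cite[Chapters 3 and 5]{YC} gives
\begin{equation}\label{entropy}
n(M,\epsilon)\lesssim\vol(M)\epsilon^{-m}+(\diam M/\epsilon)^{m-1}\lesssim(\diam M/\epsilon)^m.
\end{equation}
This proves (i). In particular $\Delta_q$ has compact resolvent. Its form domain is $\dom d\cap\dom d^*$, so $M$ has the MCP.

Part (ii) is classical if $M$ is compact. Otherwise let $M_s$ be the set of points of $M$ at distance less than $s$ from $\overline M\setminus M$. These sets form a subanalytic family, and $\vol(M_s)\to0$ as $s\to0$. Choose smooth functions with $\chi_1^2+\chi_2^2=1$, where $\chi_1$ has compact support in $M$ and equals $1$ near $M\setminus M_s$. Let $U\Subset M$ be a smoothly bounded open set containing the support of $\chi_1$.

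Multiplication by $\chi_2$ maps the form domain on $M$ into the form domain on $M_s$. Let $\mathcal N_q^{\rm Dir}(U,\cdot)$ be the counting function for full Dirichlet conditions on $U$. The IMS localization formula and the min--max principle give
$$\mathcal N_q^{\rm Dir}(U,\lambda)\le\mathcal N_q(M,\lambda)\le\mathcal N_q^{\rm Dir}(U,\lambda+c_s)+\mathcal N_q(M_s,\lambda+c_s).$$
The Dirichlet terms obey Weyl's law. By \eqref{count} and \eqref{entropy},
$$\limsup_{\lambda\to\infty}\lambda^{-m/2}\mathcal N_q(M_s,\lambda)\lesssim\vol(M_s)$$
uniformly in $s$. Letting $s\to0$ proves (ii).
\end{proof}

\appendix
\section{Appendix}

\subsection{Results from o-minimal geometry}

We quote the following theorems. As always, the data depend on $a$.

\begin{lem}\label{facts}\mbox{}
\begin{itemize}
\item[\bf(i)] {\rm(Preparation \cite{Par,LR}.)} Let $h(a,x,y)>0$ be subanalytic, with $y\in\R$. Its domain has a finite subanalytic cell decomposition such that
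$$h\asymp\alpha(a,x)|y-\theta(a,x)|^r$$
on each cell, with $\alpha,\theta$ subanalytic and $r\in\mathbb Q$.
\item[\bf(ii)] {\rm(Regular vectors \cite{V05,V23}.)} Let $Z_a\subset\R^j$ be a subanalytic family of sets with empty interior. There is a subanalytic family of uniformly bi-Lipschitz homeomorphisms of $\R^j$ which maps $Z_a$ into the union of the graphs of finitely many subanalytic, uniformly Lipschitz functions on $\R^{j-1}$.
\item[\bf(iii)] {\rm(Quasiconvex decomposition \cite{KuPa}.)} A definable family of subsets of $\R^j$ is a finite union of definable families with the following property. Any two points $x,\tilde x$ of a member are joined in it by an arc of length $\lesssim|x-\tilde x|$.
\item[\bf(iv)] {\rm(\cite{DMM}.)} Definable functions are piecewise given by terms built from the field operations, restricted analytic functions, $\exp$ and $\log$. In a model of the theory $T_{\rm an}$ of $\R_{\rm an}$, a subfield closed under roots of positive elements and under restricted analytic functions is again a model. Adjoining one element to a model of $T_{\rm an}$ enlarges the value group of the natural valuation by $\mathbb Q$-dimension at most one.
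\end{itemize}
\end{lem}

\subsection{Integrals}

We only need parameter integrals up to bounded factors. The proof below adapts Rosenlicht's asymptotic integration in Hardy fields of finite rank \cite{Ros}.

\begin{lem}\label{integral}
Let $h(a,y)>0$ be definable and integrable in $y$ over a definable interval $J_a$. Then $\int_{J_a}h(a,y)\,dy$ is comparable to a definable function of $a$.
\end{lem}

\begin{proof}
Consider a point $(a,y)$ with $y\in J_a$ in an elementary extension of $\R_{\rm an,exp}$. Let $\mathcal M\subset\mathcal K$ be the definable closures of $\R\cup\{a\}$ and $\R\cup\{a,y\}$. We claim: if $y\notin\mathcal M$, there is an $\mathcal M$-definable function $H$ such that $|H'(y)|/h(a,y)$ lies between two positive real numbers.

The claim implies the lemma. Indeed, by the compactness theorem the set of all $(a,y)$ is then covered by finitely many graphs over $a$ and finitely many definable sets, on each of which $|\partial_yH|\asymp h$ for one definable $H$. After a cell decomposition each $H$ is $C^1$ and monotone in $y$ on intervals. The integral is comparable to the sum of the absolute increments of the $H$ over these intervals.

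We prove the claim. Elements of $\mathcal K$ are germs at $y$ of $\mathcal M$-definable functions, so $\mathcal K$ carries a derivation. An $\mathcal M$-definable condition that holds at $y$ holds on an interval about $y$ with endpoints in $\mathcal M\cup\{\pm\infty\}$. We call this an $\mathcal M$-interval. On it we may assume the functions involved to be $C^1$ and monotone.

Write $h$ as a term. Let $\mathcal K_0$ be the model of $T_{\rm an}$ generated by $\mathcal M$, $y$ and the values of the subterms. By the chain rule, $\mathcal K_0$ is closed under the derivation. Let $\mathrm v$ be the natural valuation. By Lemma \ref{facts}(iv), the $\mathbb Q$-vector space
$$\Gamma=\mathrm v(\mathcal K_0^\times)/\mathrm v(\mathcal M^\times)$$
has finite dimension. For $g\in\mathcal K_0^\times$ write $[g]\in\Gamma$ for its class, and put $g^\dagger=g'/g$. If $\Gamma=0$, take $H=cy$ with a suitable $c\in\mathcal M$. So let $\Gamma\ne0$. We use the following observation:
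\begin{itemize}
\item[($*$)] If the variation of $\log|g|$ on an $\mathcal M$-interval is bounded by a real number, then $[g]=0$.
\end{itemize}
It follows by comparing $g(y)$ with the value of $g$ at a point of $\mathcal M$ in that interval.

Let $[g]\ne0$ and $[u]=0$. Then $\log|u|$ has variation bounded by a real number on an $\mathcal M$-interval. If $|g^\dagger|$ were at most a real multiple of $|u^\dagger|$, then ($*$) would give $[g]=0$. Hence $\mathrm v(u^\dagger)>\mathrm v(g^\dagger)$. Consequently
$$\vartheta([g])=\mathrm v(g^\dagger)\quad([g]\ne0),\qquad\vartheta(0)=\infty$$
is well defined. It is invariant under nonzero rational multiples, and $\vartheta(\gamma+\gamma')\ge\min\{\vartheta(\gamma),\vartheta(\gamma')\}$. Elements with distinct finite values are thus linearly independent. So there are only finitely many such values $\vartheta_1<\dots<\vartheta_r$, attained at $[g_1],\dots,[g_r]$.

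For $i<r$ put $u=g_{i+1}^\dagger/g_i^\dagger$, so that $|u|\le1$. We have $\vartheta([u])>\vartheta_i$. Otherwise $|g_{i+1}^\dagger|=|ug_i^\dagger|$ would be at most a real multiple of $|u'|$, and ($*$) would give $[g_{i+1}]=0$.

Now let $\gamma_i=[h/g_i^\dagger]$. Then $\vartheta(\gamma_1)\ge\vartheta_1$. By the preceding paragraph, $\vartheta(\gamma_i)>\vartheta_i$ implies $\vartheta(\gamma_{i+1})\ge\vartheta_{i+1}$ for $i<r$. So either $\vartheta(\gamma_i)=\vartheta_i$ for some $i$, or $\gamma_r=0$. In the first case take $H=h/g_i^\dagger$. In the second take $H=c\log|g_r|$ with a suitable $c\in\mathcal M$. In both cases $\mathrm v(H')=\mathrm v(h)$.
\end{proof}

\subsection{Families of norms}

Call a family of norms on a fixed finite dimensional space \emph{tame} if its parameter set has a finite definable partition as follows. On each part the norm is $\asymp\sum_iw_i|\lambda_i(\cdot)|$, with definable $w_i>0$ and a \emph{fixed} basis $\lambda_i$ of the dual space.

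\begin{lem}\label{tame}\mbox{}
\begin{itemize}
\item[\bf(i)] In this definition the basis may be replaced by a finite spanning set. Tameness is preserved by sums, duals, restriction to a fixed subspace, and quotients by a fixed subspace.
\item[\bf(ii)] Let $\mathsf n_x$ be tame, and let $\mathsf n_x(c)$ be moderate in $x$, uniformly in $c\ne0$. Then $\mathsf n_x\asymp\sum_iW_i(x)|\lambda_i(\cdot)|$ for all parameters, with fixed $\lambda_i$ and definable moderate $W_i$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Partition so that $w_1\ge w_2\ge\dots$. Discard each $\lambda_i$ which lies in the span of its predecessors. This leaves a basis and an equivalent norm. Sums and restrictions follow. The dual of a diagonal norm is diagonal, and quotients are dual to restrictions.

(ii) Take the functionals from all parts, and let $1/W_i$ be the dual norm of $\lambda_i$. Then $W_i$ is moderate and, by (i), comparable to a definable function. We always have $W_i|\lambda_i(c)|\le\mathsf n_x(c)$. On each part $W_i\asymp w_i$ for the basis belonging to that part, which gives the converse inequality.
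\end{proof}

On a graded space we apply this lemma in each degree.

\begin{lem}\label{quotient}
The norms \eqref{quot}, with parameters $(a,T,x)$, are tame.
\end{lem}

\begin{proof}
Adding a bounded number of definable cutting points produces a norm of which \eqref{quot} is a quotient. After partitioning the parameters, the quotient map is fixed. So we may assume that the order of all numbers $w_i$ and $\ell w_i$ is constant on each open interval between cutting points, and is independent of the parameters. The norm is comparable to the sum of the corresponding norms for the single intervals. Hence we consider one interval $(y_-,y_+)$, with data $(v_-,v_+,e)$.

As in Lemma \ref{tame}, the norm on $C$ is equivalent there to a diagonal norm in a fixed homogeneous basis, ordered by weight. We may rescale a basis vector by a fixed factor and add to it fixed multiples of lighter basis vectors of the same degree. This gives an equivalent diagonal norm with the same weights. Gaussian elimination by these operations (Barannikov's normal form \cite{Bar}) splits $C$ into one dimensional complexes and pairs $c,\tilde c$ with $\partial c=\tilde c$.

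For a one dimensional summand with weight $w$, the $p$-th power of the graph norm is comparable to
$$\int|wv|^p+|\ell wv'|^p+|wh|^p.$$
For a pair with weights $w,\tilde w$ it is comparable to
$$\int|(w+\ell\tilde w)v|^p+|\ell wv'|^p+|\tilde w\tilde h|^p+|\tilde w\tilde v|^p+\big(|wh|^p+|\ell\tilde w(\tilde v'-h)|^p\big).$$
If $\ell\tilde w\le w$, the last bracket is $\asymp|wh|^p+|\ell\tilde w\tilde v'|^p$. Otherwise it is $\asymp|w\tilde v'|^p+|\ell\tilde w(h-\tilde v')|^p$. In that case we use $h-\tilde v'$ as an unknown in place of $h$. Its integral is $e-\tilde v_++\tilde v_-$. In all cases the minimization splits, after a fixed linear change of the data, into scalar problems of two kinds:
$$\inf\Big\{\norm{Qh}_p:\int h=e\Big\}=\frac{|e|}{\norm{1/Q}_{p'}},$$
$$\mathsf m(v_-,v_+)=\inf\big\{\norm{Pv}_p+\norm{Qv'}_p:\ v(y_\pm)=v_\pm\big\}.$$
Here $P,Q>0$ are definable and $p'=p/(p-1)$. The first kind is tame by Lemma \ref{integral}.

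For the second kind we use truncation of $v$. It gives
\begin{align*}
\mathsf m(v_-,v_+)&\asymp v_-\,\mathsf m(1,1)+(v_+-v_-)\,\mathsf m(0,1)&&\text{if }0\le v_-\le v_+,\\
\mathsf m(v_-,v_+)&\asymp|v_-|\,\mathsf m(1,0)+|v_+|\,\mathsf m(0,1)&&\text{if }v_-v_+\le0,
\end{align*}
and the remaining cases are symmetric. So the dual norm of a functional $\lambda$ is comparable to the sum of $|\lambda(c)|/\mathsf m(c)$ over $c=(1,0),(0,1),(1,1)$. It suffices to show that these three values of $\mathsf m$ are comparable to definable functions. We have
$$\mathsf m(1,0)\asymp\inf_{y_-<r\le y_+}\Big(\norm P_{L^p(y_-,r)}+\norm{1/Q}_{L^{p'}(y_-,r)}^{-1}\Big).$$
For the lower bound take the first point $r$ where $v=1/2$. For the upper bound let $v$ decrease to $0$ on $(y_-,r)$ with $v'$ proportional to $Q^{-p'}$. The value $\mathsf m(0,1)$ is symmetric. Finally, distinguishing whether $v>1/2$ everywhere or not gives
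$$\mathsf m(1,1)\asymp\min\big\{\norm P_p,\ \mathsf m(1,0)+\mathsf m(0,1)\big\}.$$
Lemma \ref{integral} completes the proof.
\end{proof}

\subsection{Cutting points}

\begin{lem}\label{cuts}
Functions $y_0,\dots,y_K$ with the properties listed in Step 2 of the proof of Lemma \ref{model} exist, with $K$ and all constants independent of $a$ and $T$.
\end{lem}

\begin{proof}
Put $\tau=\log y$, $\xi=\log x$ and $\kappa=1/(pp')$. By an inf-convolution we replace each weight by a comparable definable weight $w$ such that $g(\tau,\xi)=\log w$ is uniformly Lipschitz on $\R^n$.

Take a cell decomposition such that, on each open $\tau$-interval of it, $g$ is differentiable in $\tau$ and one of the following holds: $\partial_\tau g>\kappa$ (a rise), $\partial_\tau g<-\kappa$ (a fall), or $|\partial_\tau g|\le\kappa$. Over a cell of the base, consider a rise ending at $c_1(\xi)$ and a fall beginning at $c_2(\xi)\ge c_1(\xi)$, with no rise or fall between them. Then $g-\kappa\tau$ has a local maximum at $c_1$, and $g+\kappa\tau$ has one at $c_2$. Call the maximal values $m_1(\xi)$ and $m_2(\xi)$.

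The endpoints of the intervals are continuous on the cell. Locally on the cell, each $m_i$ is therefore a maximum over a fixed interval of uniformly Lipschitz functions of $\xi$. Hence
$$\eta=\frac{m_2-m_1}{2\kappa}=\frac{c_1+c_2}2+\frac{g(c_2,\xi)-g(c_1,\xi)}{2\kappa}\in[c_1,c_2]$$
is locally Lipschitz on the cell, with a uniform constant. By Lemma \ref{facts}(iii) it is uniformly Lipschitz on each of finitely many pieces. We extend it from each piece to $\R^{n-1}$ by McShane's formula, which preserves definability.

Do this for all weights, all cells and all such pairs. Truncate the resulting functions to the interval with endpoints $\min\{-T,\log\ell\}$ and $\log(b_1\ell)$. Add these endpoints, and sort to obtain $\eta_0\le\dots\le\eta_K$. Put
$$\log y_k=\eta_k-(K-k).$$
All required properties except \eqref{poincare} are now clear.

Inside $(\eta_{k-1},\eta_k)$ no rise of a given weight precedes a fall of that weight. So there is a point with $\partial_\tau g\le\kappa$ on its left and $\partial_\tau g\ge-\kappa$ on its right. The interval $(\log y_{k-1},\log y_k)$ exceeds $(\eta_{k-1},\eta_k)$ by at most the length $K$. For $y$ to the left of that point we write $u(y)=\int_{y_{k-1}}^yu'(s)\,ds$. For $y$ to its right we integrate from $y_k$. On the range of integration
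$$w(y)\lesssim\max\{y/s,s/y\}^\kappa\,w(s).$$
Since $\kappa<\min\{1/p,1/p'\}$, H\"older's inequality shows that the kernel $\max\{y/s,s/y\}^\kappa$ defines an operator of norm $\lesssim\ell$ on $L^p(0,b_1\ell)$. Applying this to each $\lambda_i(u)$ with the weight $w_i$ proves \eqref{poincare}.
\end{proof}

\section{The results in the language of vector analysis}

For an open set $\Omega\subset\R^3$ let $H_0(\curl,\Omega)$ be the closure of the test fields in $H(\curl,\Omega)$. Let $\varepsilon,\mu$ be measurable symmetric matrix fields with eigenvalues in $[c_0^{-1},c_0]$. The nonzero eigenvalues of $\varepsilon^{-1}\curl\mu^{-1}\curl$, with the boundary condition $E\in H_0(\curl,\Omega)$, are the squares of the eigenfrequencies of the perfectly conducting cavity $\Omega$. Theorem \ref{mcp}, Remark \ref{media} and the min--max principle give the following bound. It involves no geometric quantity other than the diameter.

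\begin{theo}
Let $\Omega\subset\R^3$ be a bounded open set given by a Boolean combination of at most $k$ polynomial inequalities of degree at most $k$. Then
$$H_0(\curl,\Omega)\cap\varepsilon^{-1}H(\operatorname{div},\Omega)\hookrightarrow L^2(\Omega)$$
is compact. The number of eigenfrequencies in $(0,\omega)$, counted with multiplicity, is at most
$$c\,(1+\omega\diam\Omega)^3,$$
where $c$ depends only on $k$ and $c_0$.
\end{theo}

\end{document}
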